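\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{claim}[thm]{Claim}

\newcommand{\R}{\mathbb{R}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\bdry}{\partial}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\s}{\vskip.1in}
\newcommand{\n}{\noindent}
\newcommand{\be}{\begin{enumerate}}
\newcommand{\ee}{\end{enumerate}}

\begin{document}
\title{Notes on bounded stabilization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, within a fixed link type in $S^3$, a bounded number of stabilizations suffices in the theorems of Fuchs--Tabachnikov, Cromwell and Markov. In particular, every grid diagram simplifies monotonically to a minimal one after a number of initial stabilizations which depends only on its link type.
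\end{abstract}
\maketitle

Fuchs and Tabachnikov \cite{FT} showed that two Legendrian links of the same topological type in the standard contact $S^3$ have a common stabilization. We use the branched surfaces of Colin, Giroux and Honda \cite{CGH1,CGH2,CGH3} to make their theorem uniform. Write $S^cL$ for the result of stabilizing each component of $L$ positively $c$ times and negatively $c$ times.

\begin{thm}\label{main}
Let $\K$ be a link type in $S^3$ and $L_0$ a Legendrian representative. There is an integer $c$ such that $S^cL$ is a stabilization of $L_0$ for every Legendrian representative $L$ of $\K$. In particular, if two representatives $L$, $L'$ have the same Thurston--Bennequin and rotation numbers on each component, then $S^cL$ and $S^cL'$ are Legendrian isotopic.
\end{thm}

\begin{thm}\label{moves}
For every link type $\K$ there is an integer $c$ such that:
\be
\item Two transverse representatives with the same self-linking number on each component become isotopic after $c$ stabilizations of each component.
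\item Every grid diagram of $\K$, after at most $c$ stabilizations, can be brought to minimal size by cyclic permutations, exchange moves and destabilizations. Any two diagrams of $\K$ of size $\leq n$ are connected through diagrams of size $\leq n+c$.
\item Every braid with closure $\K$ can be brought to one fixed braid of minimal index by conjugations, exchange moves, destabilizations, and at most $c$ Markov stabilizations.
\ee
\end{thm}

The point is that $c$ is independent of the representatives. It must depend on $\K$, by the examples in \cite{EH2,ELT}. For knots, a bound which also depends on $tb$ follows from the finiteness theorem of \cite{CGH3}, and one which depends on the self-linking number follows from Guyard's transverse analog \cite{Gu}. Uniform bounds were known for types whose Legendrian representatives have been classified, as in \cite{EF,EH1,ENV}. In general they would follow from the conjecture, recorded by Dynnikov and Prasolov \cite[Conjecture 1.1]{DP2}, that a link type has finitely many nondestabilizable representatives. We neither use nor decide that conjecture.

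One aim of the conjecture is to extend Dynnikov's monotonic simplification of the unknot \cite{Dy} to all links, and (2) is such an extension. Without the initial stabilizations, simplification to minimal size is possible for torus knots and twist knots, but not in general \cite{HK}. Likewise, (3) extends the theorem of Birman and Menasco on the unlink \cite{BM1}; in their general theorem \cite{BM2} the list of moves depends on the braid index. The closest result for arbitrary link types is due to Lackenby \cite{La}, who uses arc presentations to bound the number of Reidemeister moves by a polynomial depending on $\K$. Our proof is by contradiction and gives no value for $c$.

Links are oriented and their components are numbered. Contact structures are positive and cooriented. A {\em stabilization} of $L$ is the result of any number, possibly zero, of elementary stabilizations. Let $\sigma(L)$ be the vector with entries $tb(L_i)+r(L_i)$ and $tb(L_i)-r(L_i)$, where $L_i$ runs over the components. An elementary stabilization lowers one entry by $2$, so a stabilization of $L$ is determined by its vector $\sigma$. By Bennequin's inequality \cite{Be}, $\sigma$ is bounded above on each link type.

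We use convex surfaces, Legendrian realization, the Flexibility Theorem and bypasses as in \cite{Gi,Ho1}. By {\em uniqueness on the ball} we mean Eliashberg's theorem \cite{El} that a tight contact structure on $B^3$ is determined, up to isotopy rel boundary, by its boundary foliation. Also by \cite{El}, a Legendrian link for any tight contact structure on $S^3$ determines a Legendrian isotopy class in the standard one.

\s\n
{\bf First Reduction:} Theorem~\ref{moves} follows from Theorem~\ref{main}. For (1), take positive transverse push-offs. Every transverse link is such a push-off, negative Legendrian stabilization does not change it, and positive stabilization stabilizes it.

For (2), recall that a grid diagram $R$ determines Legendrian representatives $L_+(R)$ of $\K$ and $L_-(R)$ of its mirror, and that its size is $-tb(L_+(R))-tb(L_-(R))$. Any elementary stabilization of one of them is realized by a stabilization of $R$ which preserves the other. Dynnikov and Prasolov proved the converse (\cite[Corollary 1]{DP1}; see also \cite[Theorem 1.2]{DP2}): if $L_\pm(R)$ is a stabilization of $L$, then cyclic permutations, exchange moves and destabilizations take $R$ to a diagram $R'$ with $L_\pm(R')=L$ and $L_\mp(R')=L_\mp(R)$. Fix a minimal diagram $R_0$ and apply Theorem~\ref{main} to both $L_\pm(R_0)$. After $4c$ stabilizations per component, $R$ simplifies to a diagram with the same $L_\pm$ as $R_0$, hence of minimal size. There are finitely many of these, and each is connected to $R_0$ by Cromwell's theorem \cite{Cr}. Thus every diagram can be brought to $R_0$, or to any other fixed diagram, with boundedly many stabilizations.

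For (3), we use \cite{NT}. Every braid comes from a grid diagram. Cyclic permutations and exchange moves change the braid by conjugations and exchange moves. A (de)stabilization of the diagram changes it by conjugations and at most one Markov (de)stabilization.

\s
Sections \ref{admissible}--\ref{weights} adapt the normal form of \cite{CGH1,CGH2,CGH3} to a link in the 1-skeleton; the method was first applied to this kind of question in \cite{Gu}. We give proofs because the edges may only be simplified by destabilizations. The new argument is in Sections \ref{tori}--\ref{count}. A very complicated link crosses a thick layer of parallel tori, and we push part of it through the layer. The cost of the push is fixed, because it takes place in a model which does not depend on the link.

\section{Admissible contact structures}\label{admissible}

Choose a simplicial triangulation of $S^3$ whose 1-skeleton $G$ contains a link $K$ of type $\K$. Adjust $G$ near the vertices so that $K$ is smooth and the edges at each vertex are distinct rays in a plane. Thicken $G$ to a surface with a Liouville form $\lambda$ whose skeleton is $G$. If $u$ is a normal coordinate, $du+\lambda$ defines a contact structure $\zeta$ near $G$, for which $G$ is Legendrian.

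In this model $G$ has a closed neighborhood $H$ and a contact vector field $Y$, transverse to $\bdry H$, whose flow preserves each edge and in negative time shrinks $H$ onto $G$. We take $H$ to be a union of {\em vertex balls} and of one {\em tube} $D^2\times[0,1]$ around each edge, on which
\begin{equation}\label{tube}
\zeta=\ker(\cos\theta\,dx-\sin\theta\,dy),\qquad \theta=2\pi z,\qquad Y=x\bdry_x+y\bdry_y.
\end{equation}
Arcs parallel to $\bdry_z$ are {\em vertical}. Given positive integers $m=(m_e)$, one for each edge, let $\zeta_m$ be obtained by making $\theta(z)$ increase by $2\pi m_e$ in the tube of $e$.

The 2-simplices meet the handlebody $X=S^3\setminus\Int H$ in disks, the {\em faces}, which cut $X$ into balls, the {\em cells}. A face has three {\em long sides} on the tubes and three {\em short sides} on the vertex balls. Isotop the faces so that the long sides are vertical and each short side crosses $\Gamma_{\bdry H}$. Legendrian realization of the short sides, which moves $\bdry H$ only near them, makes the boundary of each face Legendrian. We take the faces tangent to $Y$ near $\bdry H$. These choices are now fixed.

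\begin{defn}
A tight contact structure $\xi$ on $S^3$ is {\em admissible} if it equals $\zeta$ near the vertices, $G$ is Legendrian, and the twisting number of $\xi$ relative to $\zeta$ along each edge $e$ is $1-m_e$ with $m_e\geq1$. We write $|\xi|=\sum_e m_e$, and $L(\xi)$ for the Legendrian isotopy class of $K$.
\end{defn}

\begin{lemma}\label{realize}
There is a $c_0$ such that, for every representative $L$ of $\K$, we have $S^{c_0}L=L(\xi)$ for some admissible $\xi$.
\end{lemma}

\begin{proof}
Pull back the standard structure so that $K$ represents $S^{c_0}L$. By Bennequin's inequality we can choose $c_0$, independently of $L$, so that the contact framing of each component is at most that of $\zeta$. It then equals the framing of some $\zeta_m$, and by the Legendrian neighborhood theorem we may assume $\xi=\zeta_m$ near $K$. Use Darboux's theorem at the remaining vertices. Finally, approximate the remaining edges, relative to their ends, by sufficiently stabilized Legendrian arcs.
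\end{proof}

\begin{lemma}\label{position}
After an isotopy which preserves each edge, an admissible $\xi$ equals $\zeta_m$ near $H$ and has convex faces. Suppose another contact structure equals $\zeta_m$ near $H$, has convex faces with the same dividing sets up to isotopy, and is tight on each cell. Then it is isotopic to $\xi$ rel $H$.
\end{lemma}

\begin{proof}
The neighborhood theorem, relative to the vertices, identifies $\xi$ with $\zeta_m$ near $G$. The flow of $Y$ enlarges this neighborhood until it contains $H$. The faces are already standard near their boundaries, so a small perturbation makes them convex. The second statement follows from the Flexibility Theorem on the faces and uniqueness on the ball.
\end{proof}

We then say that $\xi$ is in {\em normal position}. The dividing set $\Gamma_f$ of a face $f$ has no closed component. It has $2m_e$ endpoints on the long side along $e$, and a fixed number on each short side. Hence a bound on $|\xi|$ leaves finitely many possibilities for $L(\xi)$.

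\begin{defn}
An admissible $\xi$ is {\em $c$-reducible} if there is an admissible $\xi'$ such that $|\xi'|<|\xi|$, $\sigma(L(\xi'))\geq\sigma(L(\xi))$ in each entry, and $S^cL(\xi)$ is a stabilization of $L(\xi')$.
\end{defn}

\begin{prop}\label{reduce}
There is a $c$ such that every admissible $\xi$ with $|\xi|>c$ is $c$-reducible.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{main}, assuming Proposition~\ref{reduce}]
Let $\xi'$ be as in the definition. The inequality on $\sigma$ shows that passing from $L(\xi')$ to $S^cL(\xi)$ takes at least $c$ stabilizations of each sign on each component. So $S^cL(\xi)$ is a stabilization of $S^cL(\xi')$. Starting from Lemma~\ref{realize} and iterating, we find that $S^{c+c_0}L$ is a stabilization of one of the finitely many $L(\xi)$ with $|\xi|\leq c$. By \cite{FT} there is a $c_1$ such that $S^{c_1}$ takes each of these to a stabilization of $L_0$. The constant $c+c_0+c_1$ works.
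\end{proof}

\section{The Spiral Lemma}

\begin{lemma}\label{bypass}
Let $\xi$ be in normal position. If there is a bypass in $X$ attached along a vertical arc $\{p\}\times[z_1,z_2]\subset\bdry D^2\times(0,1)$, then $\xi$ is $1$-reducible.
\end{lemma}

\begin{proof}
Add to the bypass the rectangle $[0,p]\times[z_1,z_2]$. The ends of the attaching arc lie on $\Gamma_{\bdry H}$, so the rectangle is tangent to $\xi$ along its two radial sides. We obtain a half-disk with Legendrian boundary, with twisting $-1$ along an arc of the edge $e$ and $0$ along the rest. It is otherwise disjoint from $G$. Pushing $e$ across it destabilizes $e$ (see \cite{EH1}) and lowers $m_e$ by one. The attaching arc makes a full turn inside the tube, so $m_e\geq2$ and the new structure is admissible. The link is either unchanged or destabilized once.
\end{proof}

In the rest of this section, $\xi$ is in normal position and is not $1$-reducible. ``Bounded'' means bounded independently of $\xi$. An arc of $\Gamma_f$ is {\em normal} if it joins two different long sides, and its {\em type} is this pair of sides.

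\begin{claim}\label{bands}
The number of arcs of $\Gamma_f$ which are not normal is bounded. The normal arcs of each type form a {\em band} of consecutive parallel arcs.
\end{claim}

\begin{proof}
Boundedly many arcs end on short sides. Consider an outermost arc with both ends on one long side. It gives a bypass as in Lemma~\ref{bypass}, unless it uses the first or last endpoint on that side. So at most two arcs have both ends on a given long side, and neither lies between two normal arcs of the same type.
\end{proof}

Let $\Delta$ be a cell. Round its corners, using vertical surfaces along the tubes, and give the resulting convex sphere $\Sigma$ the boundary orientation. By tightness, $\Gamma_\Sigma$ is connected. For each of the six edges $e$ adjacent to $\Delta$, choose a vertical arc $\bar e$ running along the strip in which $\Sigma$ meets the tube.

A {\em spiral} is an arc of $\Gamma_\Sigma$ which runs repeatedly, through strips and normal arcs, around the boundary of a normal triangle or quadrilateral $\alpha$, in the following way. Whenever it leaves some $\bar e$ to the left, it returns from the right two points of $\Gamma_\Sigma$ further along $\bar e$. This condition does not depend on the orientation of $\bar e$. We call $\alpha$ the {\em type} of the spiral. The next lemma is the holonomy statement of \cite[Section 2.1]{CGH1}.

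\begin{lemma}[Spiral Lemma]\label{spiral}
The curve $\Gamma_\Sigma$ contains a bounded number of disjoint spirals which together contain all but a bounded number of its normal arcs.
\end{lemma}

\begin{proof}
Let $p_1,\dots,p_k$ be the points of $\Gamma_\Sigma\cap\bar e$, in order. Let $l_i$, $r_i$ be the branches of $\Gamma_\Sigma$ to the left and right of $p_i$. Since $\Gamma_\Sigma$ is connected, there are only two ways in which it can join the six branches at $p_i,p_{i+1},p_{i+2}$:
$$l_ir_{i+2},\quad l_{i+1}l_{i+2},\quad r_ir_{i+1},\qquad\mbox{or}\qquad r_il_{i+2},\quad r_{i+1}r_{i+2},\quad l_il_{i+1}.$$
A bypass attached along $[p_i,p_{i+2}]$ from inside $\Delta$ replaces the three strands crossing this arc by the first pattern. If the second pattern occurred outside, the result would be connected and the bypass would be trivial. Trivial bypasses always exist \cite{Ho2}, so this contradicts Lemma~\ref{bypass}. Hence the first pattern occurs for every $i$.

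This prescribes the cyclic order on $\Gamma_\Sigma$ of each consecutive triple. Inductively, it places each new point between the two preceding ones. So the cyclic order of all the points is $p_1,p_3,p_5,\dots,p_6,p_4,p_2$.

Cut $\Gamma_\Sigma$ at the first two and last two points of each $\bar e$. Also discard the boundedly many components of $\Gamma_\Sigma\setminus\bigcup\bar e$ which do not simply pass from one strip to another through one normal arc. Let $\gamma$ be one of the remaining open arcs. Its successive intersections with each $\bar e$ have indices which differ by two.

Between successive intersections with $\bar e$, the arc $\gamma$ meets any other $\bar e'$ at most once. Otherwise it passes through two points $p'_j$, $p'_{j+2}$ of $\bar e'$. The arcs of $\gamma$ and $\bar e'$ between them form a closed curve disjoint from $\bar e$. The two continuations of $\gamma$ leave this curve on opposite sides, and they do not meet it again, since $p'_{j+1}\notin\gamma$. But both reach $\bar e$, which is impossible on a sphere.

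Now cut $\gamma$ at its first and last intersection with each $\bar e$. On each resulting open arc, the intersections with any two of the $\bar e$ which occur must alternate. So the sequence of edges is periodic, and each edge occurs at most once in a period. If the arc contains a full period, it follows a normal curve which crosses each edge at most once, that is, a triangle or a quadrilateral.
\end{proof}

Successive turns of a spiral are separated by exactly one strand of $\Gamma_\Sigma$. Hence a long spiral sweeps out an annulus, made of pieces of bands and strips. After two turns are dropped at each end, annuli of different types are disjoint, since a strand in both would make a full turn of both types.

Let $y_\alpha$ be the total number of full turns in the spirals of type $\alpha$, and $b_s$ the number of normal arcs of type $s$. For either cell $\Delta$ adjacent to the face of $s$, the Spiral Lemma gives
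\begin{equation}\label{counting}
b_s=\sum_{\alpha\subset\Delta,\ s\subset\bdry\alpha}y_\alpha+O(1).
\end{equation}

\section{Weights and Lutz modifications}\label{weights}

From now on, suppose Proposition~\ref{reduce} is false. Then there are admissible $\xi_n$ in normal position, with $|\xi_n|\to\infty$, such that $\xi_n$ is not $n$-reducible. We pass to subsequences freely and renumber.

By Claim~\ref{bands} we may assume that each $\Gamma_f$ is independent of $n$, except for the sizes of its bands. We may also assume that the error terms in \eqref{counting} and the parities of the $y_\alpha$ are independent of $n$, and that each $y_\alpha$ is either constant or strictly increasing. In the latter case $\alpha$ is {\em heavy}, and so are the edges and bands which it meets. Some type is heavy, because $|\xi_n|\to\infty$, and $m_e\to\infty$ for every heavy edge. Dropping some terms, we assume that $\xi_1$ has a very long spiral of each heavy type. By \eqref{counting},
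$$w_n(\alpha)={\textstyle\frac12}\bigl(y_\alpha(\xi_n)-y_\alpha(\xi_1)\bigr)$$
is a nonnegative integer solution of the matching equations of normal surface theory. Such a solution, supported on the heavy types, will be called a {\em weight}.

Let $\pi$ be a submersion from a contact manifold to a surface $F$, with Legendrian fibers. The {\em developing map} $q\mapsto d\pi(\xi_q)$ is a local contactomorphism to the bundle $ST^*F$ of cooriented tangent lines. A {\em turn} is a segment of a fiber which goes once around a fiber of $ST^*F$. The {\em Lutz modification} along a surface transverse to the fibers inserts one turn at each point of the surface.

\begin{prop}\label{carried}
There are an admissible $\xi$ and a branched surface neighborhood $N\subset S^3$ with $\xi$-Legendrian fibers such that:
\be
\item $N$ contains no vertex, and $G\cap N$ is a union of fibers disjoint from $\bdry_vN$. A fiber which meets $\bdry H$ or a face is contained in it.
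\item Each weight $w$ is realized by a normal surface $T_w$ transverse to the fibers, in a fixed compact subset of $\Int N$. It meets the tubes in horizontal disks, and each of its disks in a cell meets each fiber at most once. If $w$ is positive on all heavy types, $T_w$ is fully carried.
\item The Lutz modification of $\xi$ along $T_{w_n}$ has the same $m$ as $\xi_n$, and is isotopic to $\xi_n$ by an isotopy preserving each edge.
\ee
\end{prop}

\begin{proof}
Apply the Flexibility Theorem to the faces of $\xi_1$, rel $H$, and call the result $\xi$. We arrange that each heavy band, less its first and last arcs, lies in a rectangle ruled by Legendrian arcs parallel to the long sides, with lines of singularities between the dividing arcs. Extend these rulings and the vertical direction to a Legendrian line field near the rectangles and the tubes.

For each heavy $\alpha\subset\Delta$, take the annulus in $\Sigma$ swept out by a very long spiral. A thin neighborhood of its middle part projects along the line field onto an annulus. Identify this with a neighborhood of $\bdry D^2\subset\R^2$, with $\Delta$ on the side of $D^2$. The developing map takes values in $\R^2\times S^1$, with contact form $\cos\theta\,dx-\sin\theta\,dy$. If $\varphi$ is the angle on $\bdry D^2$, then $\theta+\varphi$ is constant on singular lines. Orient the rulings by increasing $\theta$, so that $\varphi$ decreases to the left.

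Follow a singular line once around to the left, and return along a ruling. On the first part $\theta$ increases by $2\pi$. By the definition of a spiral, on the second part it decreases by $2\pi$. So the developing map lifts to an embedding in $\R^2\times\R$, which takes the annulus into $\bdry D^2\times\R$.

The loop just described is Legendrian and meets $\Gamma_\Sigma$ twice. Take one such loop near each end of each annulus, and smooth it by a small perturbation near its corners. These loops bound disjoint convex disks in $\Delta$, each with one dividing arc. The images of the two loops bound such disks in $D^2\times\R$ as well. Since the spiral is long, the ball between the latter disks contains $D^2\times J$ for some interval $J$. By flexibility and uniqueness on the ball, our identification of the annuli extends to a contactomorphism between the two balls. The preimage of $D^2\times J$ is a {\em prism} in $\Delta$, whose Legendrian fibers extend the line field.

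Let $N$ be obtained by thickening the union of the prisms, the rectangles and the slightly shortened heavy tubes, and smoothing. This is the usual branched surface neighborhood associated with a set of normal disk types; see \cite{FO} and \cite[Section 2.3]{CGH1}. To build $T_w$, take $w(\alpha)$ horizontal disks in the prism of $\alpha$, join them in order across the thickened rectangles, and cap off in the tubes. This gives (1) and (2).

The Lutz modification along $T_{w_n}$ adds $2\sum_{s\subset\bdry\alpha}w_n(\alpha)$ parallel arcs to the band $s$, the sum being taken in one adjacent cell. By \eqref{counting}, the faces acquire the dividing sets of $\xi_n$, and so the tubes acquire its twisting. To apply Lemma~\ref{position}, it remains to check that each cell $\Delta$ stays tight. For this we may slide $T_{w_n}$ along the fibers, which preserves $\Delta$, until it meets the rounded cell only in the prisms. The modification then replaces each ball between two of our convex disks by a longer ball in $D^2\times\R$. Thus the new cell is a boundary connected sum of tight balls, and is tight \cite{Co}.
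\end{proof}

\section{Solid tori bounded by carried surfaces}\label{tori}

Fix a weight $w_*$ which is positive on all heavy types, and let $\T=T_{w_*}$. As observed in \cite{CGH2}, $\T$ is transverse to $\xi$, so its components have Euler characteristic zero. In $S^3$ they are tori.

Thicken $\T$ along the fibers to $\Lambda=\T\times[-1,1]\subset N$, with $\bdry_hN\subset\bdry\Lambda$. Let $Z$ be the closure of $S^3\setminus N$. Then
$$S^3\setminus\Int\Lambda=Z\cup E,$$
where $E$ is an interval bundle with horizontal boundary in $\bdry\Lambda$ and vertical boundary $\bdry_vN$.

Choose integers $M_n\geq0$ with $M_n\to\infty$ and $w_n\geq2M_nw_*$. Modify $\xi$ along $T_{w_n-2M_nw_*}$, and then $M_n$ times along each of $\T\times\{\pm\frac12\}$. Call the result $\eta_n$. By \cite[Lemma 1.4]{CGH2}, a contact structure which is tangent to the fibers and equals $\xi$ outside $N$ is determined by its twisting over each sector, up to an isotopy along the fibers rel $\bdry N$. This twisting is additive in the weights. So by Proposition~\ref{carried} we may replace $\xi_n$ by $\eta_n$. All the $\eta_n$ equal $\xi$ on a fixed neighborhood of $Z$, and each half of each fiber of $\Lambda$ makes more than $M_n$ turns.

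We have no bound for $\eta_n$ on $E$. To study it, let $F$ be the union of those components of the base of $E$ which have nonempty boundary, embedded as a section. Let $P=F\cap G$, and let $\F_n$ be the characteristic foliation of $\eta_n$ on $F$. It is cooriented and nonsingular. It is independent of $n$ on a collar $C$ of $\bdry F$, which we take disjoint from $P$. Perturb the section, first for $\xi$ and then for each $n$ outside $C$, so that the closed leaves of $\F_n$ are hyperbolic and miss $P$.

Let $F^0\subset F$ be the complement of a smaller collar. We choose $\bdry F^0\subset C$ to consist of polygons whose sides are alternately {\em flat}, i.e., contained in leaves, and transverse. The flat sides can be displaced independently, and there are only countably many positions to avoid. So we may assume that, for every $n$, they lie on distinct nonclosed leaves of $\F_n$.

By Schwartz's theorem \cite{Sc}, a nonempty compact union of complete leaves in $F^0$ contains a closed leaf. Since hyperbolic leaves are isolated among closed leaves, $F^0$ contains only finitely many closed leaves of $\F_n$, all in its interior. Let $\mathcal{Q}_n$ be the set of vertical annuli of $E$ over them. (They are annuli because the leaves are two-sided and $E$ is orientable.)

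\begin{claim}\label{incompressible}
No embedded disk meets an annulus $Q\in\mathcal{Q}_n$ exactly along its own boundary, in a curve essential in $Q$. In particular, $\bdry Q$ is essential in $\bdry\Lambda$.
\end{claim}

\begin{proof}
The closed leaf is a Legendrian core of $Q$. Since the fibers are Legendrian, $Q$ gives its contact framing. Such a disk would make it an unknot with $tb=0$, but $\eta_n$ is tight.
\end{proof}

Each of these closed leaves has a thin annular neighborhood in $\Int F^0\setminus P$, bounded by closed transversals. Remove from $Z\cup E$ the part of $E$ over the interiors of these neighborhoods. The components of what remains are the {\em pieces}. Topologically, we have cut $Z\cup E$ along $\mathcal{Q}_n$.

\begin{lemma}\label{solid}
For each $n$ there are a piece $U_n$, a solid torus $W_n\supset U_n$, and a ball $B_n\subset\Int W_n$ such that $W_n\setminus B_n\subset U_n$. Moreover, $A_n=\bdry W_n\cap\bdry\Lambda$ is either
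\be
\item all of $\bdry W_n$, or
\item an annulus, with $(W_n,A_n)\cong(A_n\times[-1,0],A_n\times\{0\})$.
\ee
\end{lemma}

\begin{proof}
Among balls whose boundary misses $\Lambda$ and $\mathcal{Q}_n$, choose one which contains the least positive number of components of $\Lambda$. Let $\Lambda'$ and $\mathcal{Q}'$ be the parts of $\Lambda$ and $\mathcal{Q}_n$ inside it, and let $B$ be the complementary ball.

We claim that no sphere disjoint from $\Lambda'$ has components of $\Lambda'$ on both sides. Such a sphere can be taken disjoint from $B$. Surger it along innermost disks in $\mathcal{Q}'$, keeping each time a sphere which still separates $\Lambda'$. No essential circle of intersection can remain, since one innermost on the sphere would contradict Claim~\ref{incompressible}. The resulting sphere contradicts minimality.

So each component of $S^3\setminus\Int\Lambda'$ is irreducible. Tori in $S^3$ are compressible, and by an innermost disk argument some component has compressible boundary. This component is a solid torus. If it contains no annulus of $\mathcal{Q}'$, call it $W_n$. Otherwise these annuli are incompressible in it, hence boundary-parallel, and we let $W_n$ be an outermost region of parallelism. If $B\subset W_n$, take $B_n=B$. If not, $B$ is disjoint from $W_n$, and any small ball will do.
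\end{proof}

\begin{rmk}
The ball $B_n$ is needed because, for example, the boundaries of two disjoint knot exteriors need not cut off a solid torus. We never control the part of $G$ inside it. Instead, we only move this ball by contact embeddings.
\end{rmk}

\begin{lemma}\label{meets}
The surface $A_n$ meets $G$.
\end{lemma}

\begin{proof}
Every component of $\T$ is normal and so meets $G$. This settles (1). In case (2), suppose $A_n\cap G=\emptyset$. Then $G$ misses $\bdry W_n$. It is connected and meets the component of $\Lambda$ adjacent to $A_n$, so it misses $W_n$.

A fiber of the vertical annulus in $\bdry W_n$ is homotopic in $W_n$, rel endpoints, to a path in $A_n$. Prolong it through $\Lambda$ to $\T$, and retract $S^3\setminus G$ onto $X$ along $Y$. We obtain a segment of a fiber, contained in one closed cell, which has two distinct endpoints on $\T$ and is homotopic in $X$ to a path in $\T\cap X$.

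In the universal cover of $X$, the cells are arranged in a tree. A normal disk meets each face in at most one arc. So a chain of distinct adjacent normal disks never backtracks in the tree, and a component of the preimage of $\T\cap X$ meets each cell in at most one disk. Hence both endpoints lie on the same normal disk. This contradicts Proposition~\ref{carried}(2).
\end{proof}

\section{Reduction to a fixed model}

We may assume that all the $U_n$ contain the same components of $Z$ and the same points of $P$. Since $\bdry W_n$ is compressible in $U_n$, the piece $U_n$ is not an interval bundle over a closed surface. So the rest of $U_n$ is the part of $E$ over a subsurface $F_n\subset F$. The foliations $\F_n$ may oscillate more and more on $F_n$, but this can be undone by diffeomorphisms.

\begin{lemma}[Straightening Lemma]\label{straighten}
After passing to a subsequence, there are diffeomorphisms $g_n:F_1\to F_n$, fixing the points of $P$ and a neighborhood of $F_1\cap\bdry F$, such that the cooriented line fields $g_{n*}\F_1$ and $\F_n$ are nowhere opposite.
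\end{lemma}

\begin{proof}
Since $U_n$ is connected, either $F_n$ is connected or each of its components meets $\bdry F$. No closed leaf bounds a disk, so $\chi(F_n)$ is bounded below. Hence $F_n$ has boundedly many boundary circles.

The surface $F^0_n=F_n\cap F^0$ is bounded by fixed polygons and by closed transversals. It contains no closed leaf. By Schwartz's theorem, all its leaves are compact arcs. Mark one point on each closed transversal in its boundary. Call a leaf {\em special} if it contains a marked point, a point of $P$, or a flat side. There are boundedly many special leaves, and each contains at most one flat side. They cut the transverse boundary into boundedly many intervals. The other leaves join these intervals in pairs and fill product rectangles.

There are finitely many such patterns. Pass to a subsequence on which the pattern is constant, taking into account coorientations and the positions of $P$ and of the sides and corners of $F^0$. We can then define $g_n:F^0_1\to F^0_n$ taking $\F_1$ to $\F_n$. Start with the identity near the flat sides. Extend over disjoint flow boxes around the special leaves, fixing $P$, and then over the rectangles.

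Near a transverse side of $F^0$, take coordinates in which $F^0=\{x\leq0\}$ and the common foliation is $dy=0$. After an adjustment along the leaves, $g_n(x,y)=(x,h_n(y))$. Here $h_n$ is increasing, and is the identity near the ends of the side. For $x\geq0$ put
$$g_n(x,y)=\bigl(x,\ \rho(x)h_n(y)+(1-\rho(x))y\bigr),$$
where $\rho$ is a cutoff function equal to $1$ near $0$, and extend by the identity. In this region both $g_{n*}\F_1$ and $\F_n$ are positively transverse to $\bdry_y$, so they are not opposite.
\end{proof}

Let $A$ be a part of the boundary of a contact manifold, transverse to the contact planes. The {\em completion} along $A$ is obtained by attaching the part of the fiberwise universal cover of $ST^*A$ which lies beyond the section given by the characteristic foliation. We write this part as $A\times[0,\infty)$. The rays $\{p\}\times[0,\infty)$ are Legendrian, their coordinate $t$ counts turns, and $t\mapsto t+1$ is contact.

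Write $(W,A,B)=(W_1,A_1,B_1)$. Let $(\widehat W,\eta)$ be the completion of $(W,\eta_1)$ along $A$, and put $W^k=W\cup(A\times[0,k])$. Extend $G\cap W$ and $K\cap W$ by rays to $\widehat G\supset\widehat K$. By Lemma~\ref{meets}, $\widehat G$ contains at least one ray. After moving $\bdry B$ inside $U_1$, we may assume that $B$ is contactomorphic to the round ball in standard $\R^3$, and that $\bdry B$ is transverse to $G$.

\begin{prop}\label{model}
For each $k$ and all large $n$, there is a contact embedding $j_n:(W^k,\eta)\to(S^3,\eta_n)$ such that $j_n^{-1}(G)$ and $j_n^{-1}(K)$ agree with $\widehat G$ and $\widehat K$ outside $B$.
\end{prop}

\begin{proof}
Let $\widehat U_n$ be the completion of $(U_n,\eta_n)$ along $U_n\cap\bdry\Lambda$, and $U_n^k$ the part where $t\leq k$. If $k\leq M_n$, then $U_n^k$ embeds in $(S^3,\eta_n)$ along the half-fibers of $\Lambda$. The preimage of $G$ is $G\cap U_n$, extended along rays.

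The developing map identifies the part of $\widehat U_n$ over $F_n$ with the fiberwise universal cover of $ST^*F_n$, based at the section $\F_n$. By the Straightening Lemma, $g_n$ lifts to a contactomorphism of these covers which moves the base section by less than half a turn. It is the identity near $\bdry F$. So it extends, by the identity on $Z\cap U_1$ and on the rays issuing from it, to a contactomorphism $\widehat U_1\to\widehat U_n$ which respects $G$ and $K$.

Suppose the part of $U_1$ over $F_1$ lies within $k_0$ turns of the section. The lift takes turns to turns, so it takes $U_1^k$ into $U_n^{k+k_0+1}$. For large $n$ this embeds in $S^3$. Restricting, we obtain $j_n$ on $W^k\setminus\Int B$. The sphere $j_n(\bdry B)$ bounds a tight ball on the other side, and $j_n$ extends over $B$ by uniqueness on the ball.
\end{proof}

\section{The Pushing Lemma}

We now work in the fixed manifold $\widehat W$. Put $\Omega=B\cup(\widehat G\cap W)$. Below, supports are compact subsets of $\Int\widehat W$.

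\begin{defn}
A {\em push} is a pair $(\phi,\Phi)$, where:
\be
\item $\phi$ is the end of a compactly supported isotopy, it is contact near $\Omega$, and $\phi(\widehat G)$ is Legendrian;
\item $\Phi:\eta\to\phi^*\eta$ is an isomorphism of oriented plane bundles, equal to the identity near $\Omega$ and outside a compact set.
\ee
For each ray $p$ of $\widehat G$, let $a_p$ be the twisting number of $\phi^*\eta$ relative to $\eta$ along $p$. Let $b_p$ be the winding number of $\Phi(\bdry_t)$ relative to $\bdry_t$ along $p$.
\end{defn}

Removing a turn from a ray raises its twisting number by one.

\begin{lemma}[Pushing Lemma]\label{push}
There is a push with $a_p>|b_p|$ for every ray $p$ of $\widehat G$.
\end{lemma}

We treat the two cases of Lemma~\ref{solid} separately. Note that each $W^k$ is tight, by Proposition~\ref{model}.

\subsection{Case 1}

Suppose $A=\bdry W$. The argument is a version of the Degree Lemma of \cite{CGH2}. Move $A$ slightly along the rays so that it is convex, and move its integer translates in the same way. The $W^k$ are then tight solid tori with the same germ along the boundary. There are finitely many such structures up to isotopy rel boundary \cite{Ho1}. So for some $k,d\geq1$ there is a contactomorphism $W^k\to W^{k+d}$ which equals $t\mapsto t+d$ near the boundary.

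Extend it to a compactly supported diffeomorphism $\phi$ by reparametrizing $t\geq k$. A diffeomorphism of a solid torus rel boundary is isotopic to the identity, so (1) holds. The structure $\phi^*\eta$ equals $\eta$ on $W^k$ and for large $t$. In between, it is tangent to the rays and makes $d$ fewer turns. Let $\Phi$ fix $\bdry_t$ there and be the identity elsewhere. Then $a_p=d$ and $b_p=0$.

\subsection{Case 2}

Suppose $A$ is an annulus, so that $\widehat W\cong A\times[-1,\infty)$. Each component of $\bdry A$ lies over a closed transversal of $\F_1$. Hence the characteristic foliation of $A$ has no net rotation relative to the tangent of a core circle $\delta$ of $A$. It follows that $\delta\times[0,\infty)$ contains circles of singularities. Each is a Legendrian core of $\widehat W$, and its contact framing is the product framing.

Take $k$ large and shrink $W^k$ slightly, keeping one such circle in the boundary. Round the corners and perturb. We obtain a solid torus $V\subset\Int\widehat W$, with $\Omega\subset\Int V$, whose boundary is convex with dividing curves parallel to $\delta$. We may assume that $\Int V$ contains another such circle $\gamma\subset A\times(0,\infty)$.

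\begin{claim}\label{shrink}
There is a contact embedding $\iota$ of $V$ into an arbitrarily small neighborhood of $\gamma$, which is smoothly isotopic to the inclusion.
\end{claim}

\begin{proof}
By flexibility, assume $\bdry V$ is ruled by Legendrian meridians. By uniqueness on the ball, $\eta|_V$ is determined by the dividing set $\Gamma$ of a convex meridian disk, with its signs. This is a system of disjoint arcs.

A standard neighborhood of $\gamma$ is $D'\times S^1$, with an $S^1$-invariant contact structure whose dividing set on $D'$ is one arc. Some subdisk $D\subset D'$ meets this arc in a copy of $\Gamma$. Indeed, draw the planar tree dual to $\Gamma$ in $D'$, working outward from a root, with positive and negative vertices on their respective sides and each edge crossing the arc once. Then take a thin neighborhood of the tree. After Legendrian realization of $\bdry D$, the solid torus $D\times S^1$ is contactomorphic to $V$. Orient $S^1$ like the core of $V$. The embedding then preserves the oriented core up to isotopy, and preserves the product framing, so it is isotopic to the inclusion.
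\end{proof}

We take $\iota(V)\subset\Int V\cap(A\times(0,\infty))$, and extend $\iota$ by a compactly supported isotopy to a diffeomorphism $\phi_0$. Two further isotopies, fixed near $\iota(V)$, first move the rest of $\phi_0(\widehat G)$ into $A\times(0,\infty)$ and then make it Legendrian. The first uses the product structure of $\widehat W$, and the second is Legendrian approximation of arcs. Thus $\phi_0$ satisfies (1).

The isotopy gives a compactly supported isomorphism $\Phi_0:\eta\to\phi_0^*\eta$. Over $V$ it is an automorphism of $\eta$. Up to homotopy this is a map $V\to S^1$, of some degree $q$ on $\gamma$. View the Legendrian knots $\iota^i(\gamma)$, $i\in\mathbb{N}$, in $S^3$ by Proposition~\ref{model}. They have the same knot type and the same $tb$, and their rotation numbers form an arithmetic progression with difference $\pm q$. By Bennequin's inequality, $q=0$. So we may take $\Phi_0$ to be the identity on $V$, and $(\phi_0,\Phi_0)$ is a push. Call its invariants $a_p^0$, $b_p^0$.

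Choose a compact set $A'\times[t_0,t_1]\subset\Int A\times(0,\infty)$ whose interior contains $\iota(V)$ and the part of $\phi_0(\widehat G)$ where $t<t_1$. Take $t_1$ beyond the supports of $\phi_0$ and $\Phi_0$. Let $\tau$ be a diffeomorphism with compact support in $\Int A\times(0,\infty)$, which preserves every ray and translates $A'\times[t_0,t_1]$ by an integer $d>0$. Then $\tau$ is contact on this set, and $\tau^*\eta$ makes $d$ fewer turns along each ray above it.

Put $\phi=\tau\circ\phi_0$. There is an isomorphism $\eta\to\tau^*\eta$ which fixes $\bdry_t$ and is the identity wherever the two oriented planes agree. Pull it back by $\phi_0$ and compose with $\Phi_0$ to define $\Phi$. This is a push with $a_p=a_p^0+d$ and $b_p=b_p^0$. Taking $d$ large proves the Pushing Lemma. \qed

\section{Counting the stabilizations}\label{count}

We need the Fuchs--Tabachnikov theorem for tangles. The proof is the convex surface argument of Ding and Geiges \cite{DG}, with disks in place of annuli.

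\begin{lemma}\label{relative}
Let $\lambda_0$, $\lambda_1$ be properly embedded Legendrian 1-manifolds, with finitely many components, in a contact 3-manifold without boundary. If they are related by a compactly supported smooth isotopy, then they have stabilizations which are related by a compactly supported Legendrian isotopy.
\end{lemma}

\begin{proof}
Having a common stabilization is an equivalence relation. We allow Legendrian arcs to have corners, which can be smoothed uniquely up to isotopy \cite{EF}. Replace the smooth isotopy by finitely many moves, each of which pushes an arc $\beta_0$ to an arc $\beta_1$ across an embedded disk. After a small Legendrian perturbation of $\lambda_1$, and by general position, all these arcs form an embedded graph together with $\lambda_0\cup\lambda_1$. Make this graph Legendrian by an isotopy fixing $\lambda_0\cup\lambda_1$. It is now enough to treat one move, with $\beta_0$ and $\beta_1$ Legendrian.

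Stabilize both arcs until their twisting relative to the disk is negative, and make the disk convex. An outermost dividing arc with both ends on one $\beta_i$ gives a bypass in the disk, across which we destabilize $\beta_i$. When no such arc is left, either the two sides coincide or all dividing arcs run from one side to the other. In the latter case, by the Flexibility Theorem, we may foliate the disk by Legendrian arcs joining its corners. These give a Legendrian isotopy. So the stabilized arcs are stabilizations of the same arc, and have a common stabilization.
\end{proof}

Fix a push $(\phi,\Phi)$ as in the Pushing Lemma.

\begin{lemma}\label{ball}
There is a compactly supported contact isotopy $\psi_t$ of $\Int\widehat W$ such that $\psi_1^{-1}\phi$ is isotopic to the identity with compact support in $\Int\widehat W\setminus B$.
\end{lemma}

\begin{proof}
Let $B'$ be a slightly larger standard ball on which $\phi$ is contact. Shrinking $B'$ to its center identifies, up to homotopy, the space of its orientation-preserving embeddings in $\Int\widehat W$ with the bundle of oriented frames. Using contact dilations, it identifies the space of contact embeddings with the circle bundle of $\eta$; see \cite[Section 2.6]{Ge}. The inclusion of fibers $SO(2)\to SO(3)$ is onto on $\pi_1$. So a path of embeddings with contact endpoints is homotopic, rel endpoints, to a path of contact embeddings.

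Apply this to $\phi_t|_{B'}$, where $\phi_t$ is an isotopy from the identity to $\phi$. Extend the new path to a contact isotopy $\psi_t$. The loop of embeddings $\psi_t^{-1}\phi_t|_{B'}$ is contractible. Lifting a contraction by the isotopy extension theorem gives an isotopy from the identity to $\psi_1^{-1}\phi$ which fixes $B'$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{reduce}]
Apply Lemma~\ref{relative} in $\Int\widehat W\setminus B$ to $\widehat K\setminus B$ and its image under $\psi_1^{-1}\phi$. Let $c$ be the number of stabilizations used. Choose $k$ so that $\Int W^k$ contains the supports of $\phi$, $\Phi$, $\psi_t$, the stabilizations and the Legendrian isotopy. None of these data depends on $n$.

For large $n$, transport them by the embedding $j_n$ of Proposition~\ref{model}, and extend by the identity. Let $\phi_n$ be the resulting diffeomorphism of $S^3$, and put $\eta_n'=\phi_n^*\eta_n$. This structure is tight, agrees with $\eta_n$ near the vertices, and is tangent to $G$. Along $G$ it differs from $\eta_n$ only on the images of the rays.

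The number $m_e$ drops by the sum of the $a_p$ over the rays which map into $e$. These edges are heavy, so $\eta_n'$ is admissible for large $n$. Since there is at least one ray, $|\eta_n'|<|\eta_n|$.

On a component of $K$, the invariant $tb$ rises by $\sum a_p$, summed over its rays. Transporting a trivialization of $\eta_n$ by $\Phi$, we see that its rotation number changes by $\sum\pm b_p$. Hence $\sigma(L(\eta_n'))\geq\sigma(L(\eta_n))$.

Finally, $L(\eta_n')$ is the class of $\phi_n(K)$ in $(S^3,\eta_n)$. The contact isotopy of Lemma~\ref{ball} carries $\phi_n(K)$ to a link which agrees with $K$ in $j_n(B)$ and outside $j_n(W^k)$. By the choice of $c$, a stabilization of this link is obtained from $K$ by at most $c$ stabilizations. So $S^cL(\eta_n)$ is a stabilization of $L(\eta_n')$.

Thus $\eta_n$, and hence $\xi_n$, is $c$-reducible for all large $n$. For $n\geq c$ this contradicts the choice of $\xi_n$.
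\end{proof}

\end{document}
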